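\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage{titlesec}
\titleformat{\section}{\centering\normalsize\normalfont\scshape}{\thesection.}{0.5em}{}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\E}{\mathbf{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{detailed}{Theorem \ref{thm:main}'}
\theoremstyle{remark}
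\newtheorem{remark}[theorem]{Remark}

\title{\bfseries\large OPERATOR GROWTH UP TO THE SCRAMBLING TIME\\ IN THE SACHDEV--YE--KITAEV MODEL}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\small\noindent{\scshape Abstract.} We prove that operators in the fermionic $p$-spin glass, the Sachdev--Ye--Kitaev model, grow exponentially until they involve almost all of the $n$ particles. For every fixed even $p\ge4$ and at infinite temperature, the size of a time-evolved fermion is asymptotically equal to the sum of the ladder diagrams for all times up to $\lambda^{-1}\log n-O(\log\log n)$. This sum is of order $e^{\lambda t}$, where $\lambda>0$ is the Lyapunov exponent. The range of times is optimal up to the $\log\log n$ correction. In particular, the size reaches $n/(\log n)^{C}$ at time $\lambda^{-1}\log n+O(\log\log n)$. This confirms the predicted logarithmic scrambling time, including its constant, for a threshold within a power of $\log n$ of the system size.

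\medskip
\noindent\emph{Keywords.} Quantum spin glass, SYK model, Quantum chaos, Fast scrambling, Moment method

\smallskip
\noindent{\bf AMS Subject Classification.} 60B20, 81Q50, 82C10, 82D30
\end{quote}

\section{Introduction}

Seen through its density of states, a quantum spin glass with few-body interactions cannot be told apart from a classical one. Erd\H os and Schr\"oder \cite{ES} showed that this density is Gaussian for the $p$-spin model on $n$ particles if $p\ll\sqrt n$. Noncommutativity becomes visible only at $p\sim\sqrt n$, where two typical interaction terms begin to overlap. The same transition occurs in the fermionic version of the model \cite{FTW}, which is known as the Sachdev--Ye--Kitaev (SYK) model \cite{SY,Kitaev}. On the basis of the numerical gap statistics in \cite{KLW}, it was suggested in \cite{ES} that such Hamiltonians are nevertheless chaotic even for fixed $p$. Much has recently been proved about the free energy and the spectral edge of the SYK model \cite{GPSZ,He1,BKM}, and about its local density and eigenvectors \cite{BC,He2}. These results do not address chaos, and the gap statistics for fixed $p$ remain out of reach.

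The other standard signature of many-body chaos is dynamical. Under the Heisenberg evolution a one-particle observable should spread over exponentially many particles, and hence over the whole system within a time of order $\log n$. Sekino and Susskind \cite{SS} called such systems \emph{fast scramblers}, and the SYK model is the principal candidate. Its out-of-time-order correlator is given, to first order in $1/n$, by a sum of ladder diagrams that grows like $e^{\lambda t}/n$ \cite{Kitaev,MS,RSS,QS}. This suggests the scrambling time $\lambda^{-1}\log n$. However, the computation takes $n\to\infty$ at a fixed time, while the conclusion concerns times that diverge with $n$.

The rigorous results at such times that we know of go in one direction only. Lucas \cite{Lucas}, and Chen and Lucas \cite{CL}, proved that operators grow \emph{at most} exponentially. Thus scrambling takes at least a time $c\log n$, with a constant that is not sharp. The examples of fast scrambling in \cite{LSHOH} are either time dependent or built from commuting terms.

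In this paper we prove that the ladder approximation holds, with a relative error tending to zero, until the operator involves $n/(\log n)^{C}$ particles. This gives the sharp constant in the lower bound on the scrambling time. More importantly, it shows that the exponential growth really continues for that long, for typical couplings and for every fixed even $p\ge4$.

We should say what is not proved. We stop a power of $\log n$ short of operators of size $cn$, so we do not describe the saturation of the growth. We work at infinite temperature and make no statement about gap statistics. Finally, our proof uses the Majorana algebra in an essential way and does not cover the Pauli version of the model studied in \cite{ES}.

Our approach is a moment method, and the threshold $\sqrt n$ of \cite{ES} reappears in it. A time-evolved fermion is approximated by a polynomial in the couplings whose monomials are indexed by trees. Such an approximation works only for trees of size below $\sqrt n$, since larger trees intersect themselves. But two operators of size $\sqrt n$ already overlap with positive probability. It is therefore enough to evolve one fermion forwards and another one backwards, each for half of the time.

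Two points make this work. First, if the trees are summed over \emph{all} labellings and are normal ordered, then the approximation error is quadratically small compared with the anticommutator that we want to measure (Lemma \ref{lem:intertwine}). Second, the Wick expansion for products of several trees converges absolutely almost up to size $\sqrt n$ (Lemma \ref{lem:patterns}). The tree picture of the limiting dynamics is due to Roberts, Stanford and Streicher \cite{RSS}, and the generating function used in the Appendix is that of Qi and Streicher \cite{QS}. Splitting the time into two halves is a familiar device in semiclassical analysis \cite{AN} and in the physics of out-of-time-order correlators \cite{GKZ}.

\section{Model and main results}

Fix an even integer $p\ge4$ and put $d:=p-1$. For even $n$, let $\psi_1,\dots,\psi_n$ be Hermitian $2^{n/2}\times2^{n/2}$ matrices with $\{\psi_i,\psi_j\}=2\delta_{ij}$. For $Q\subset\{1,\dots,n\}$ we write $\psi_Q$ for the product of the $\psi_i$, $i\in Q$, in increasing order. These products are orthonormal with respect to the normalised trace $\tr$. The Hamiltonian is
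\begin{equation}\label{eq:H}
H:=i^{p/2}\,\frac J2\sum_{|a|=p}g_a\psi_a,\qquad J:=\sqrt{d!/n^{d}},
\end{equation}
where $a$ runs over the $p$-element subsets and the $g_a$ are independent standard Gaussians. We extend the couplings to an antisymmetric tensor $g_{j_1\dots j_p}$. The normalisation makes a single fermion evolve on a time scale of order one. The constants $c,C>0$ depend only on $p$ unless indicated otherwise.

We expand $\psi_x(t):=e^{itH}\psi_xe^{-itH}=\sum_Qc_Q(t)\psi_Q$. Only sets of odd cardinality occur, and $\sum_Q|c_Q(t)|^2=1$. The \emph{out-of-time-order correlator} and the \emph{size} of $\psi_x(t)$ are
\[
C_{xy}(t):=\frac14\tr\{\psi_x(t),\psi_y\}^2=\sum_{Q\ni y}|c_Q(t)|^2,\qquad
s_x(t):=\sum_yC_{xy}(t)=\sum_Q|Q|\,|c_Q(t)|^2 .
\]
Thus $0\le C_{xy}\le1$ and $1\le s_x\le n$, and $s_x(0)=1$.

The prediction for the size is expressed by two Volterra equations. Let $G$ be the even function with $G(0)=1$ that solves the Schwinger--Dyson equation
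\begin{equation}\label{eq:SD}
G'(t)=-\int_0^tG(t-s)G(s)^d\dd s .
\end{equation}
Let $M$ be the continuous solution of the ladder equation
\begin{equation}\label{eq:ladder}
M(t,t')=G(t)G(t')+d\int_0^t\!\!\int_0^{t'}G(t-s)G(t'-s')G(s-s')^{d-1}M(s,s')\dd s'\dd s ,
\end{equation}
and put $m(t):=M(t,t)$. We shall see that $G$ exists for all times and is positive definite. Hence $G^{d-1}$ is the Fourier transform of a probability measure $\nu$. For $\gamma>0$ we define an operator on $L^2(\R)$ by
\[
B_\gamma\phi:=d\,f_\gamma\cdot\bigl(\nu*(f_\gamma\phi)\bigr),\qquad
f_\gamma(\omega):=|\widehat G(\gamma/2+i\omega)|,\qquad
\widehat G(z):=\int_0^\infty e^{-zt}G(t)\dd t .
\]
This is the symmetrised form of the retarded ladder kernel.

\begin{prop}\label{prop:lambda}
There is exactly one $\lambda>0$ with $\|B_\lambda\|=1$. It satisfies $c\,e^{\lambda t}\le m(t)\le Ce^{\lambda t}$ for all $t\ge0$.
\end{prop}

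Since $s_x(t)\le n$, the size cannot follow $m(t)$ beyond the time $\lambda^{-1}\log n+O(1)$. Our main result states that it does follow $m(t)$ almost until then.

\begin{theorem}\label{thm:main}
Let $p\ge4$ be even and let $t_n:=\lambda^{-1}(\log n-120\log\log n)$. Then
\[
\max_{1\le x\le n}\ \sup_{0\le t\le t_n}\Bigl|\frac{s_x(t)}{m(t)}-1\Bigr|\longrightarrow0
\]
in probability as $n\to\infty$.
\end{theorem}

A detailed version, with an explicit error and a statement on the individual correlators $C_{xy}$, is given in Section \ref{sec:finite}. We have not optimised the powers of $\log n$. Let $\tau_x(K):=\inf\{t\ge0:s_x(t)\ge K\}$. Theorem \ref{thm:main} and Proposition \ref{prop:lambda} immediately give the following.

\begin{cor}[Scrambling time]\label{cor:time}
With probability tending to one,
\[
\bigl|\tau_x(K)-\lambda^{-1}\log K\bigr|\le C\qquad\text{for all $x$ and all }1\le K\le n/(\log n)^{121}.
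\]
In particular, the size $n/(\log n)^{121}$ is reached at time $\lambda^{-1}\log n+O(\log\log n)$, and no larger size is reached earlier.
\end{cor}

\begin{remark}
The late-time behaviour does not depend on the Gaussian law. Suppose that the couplings are independent, with mean zero, variance one and uniformly bounded third absolute moments. Duhamel's formula gives $|\partial_{g_a}^3C_{xy}(t)|\le C(tJ)^3$. If we replace the couplings by Gaussians one at a time, then $\E C_{xy}(t)$ therefore changes by $O(n^p(tJ)^3)=O(t^3n^{-1/2})$ in total. By \eqref{eq:mean} below, $\E s_x(t)=(1+o(1))m(t)$ still holds when $n^{1/2}(\log n)^4\le e^{\lambda t}\le n/(\log n)^{120}$.
\end{remark}

\section{Growth of trees}\label{sec:trees}

We first describe the dynamics at $n=\infty$. A \emph{tree} is either a single edge $\bullet$ or an ordered $d$-tuple $(T_1,\dots,T_d)$ of trees. The latter is drawn as an edge whose lower end is a vertex, from which $T_1,\dots,T_d$ hang in this order. The top edge of a tree is its \emph{root edge}. An edge whose lower end is not a vertex is a \emph{leaf}, and that end is its \emph{tip}. A tree with $N$ vertices has $S=(d-1)N+1$ leaves and $dN+1$ edges. Its \emph{height} is the largest number of edges on a path from the root edge to a leaf. A function on the set $\T$ of all trees is called \emph{symmetric} if it does not change when the subtrees at any vertex are reordered.

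We write $T\to T'$ if $T'$ arises from $T$ by attaching a vertex with $d$ new leaves to a leaf of $T$. On $\ell^2(\T)$ we define
\[
L_+T:=\sum_{T\to T'}T',\qquad L_-:=L_+^*,\qquad L:=L_+-L_- .
\]
These operators preserve symmetric functions. A tree has $S$ successors and at most $N$ predecessors, so $L_\pm$ have norm at most $C(N+1)$ on the trees with $N$ vertices. Hence finitely supported functions are analytic vectors, and $L$ is essentially skew-adjoint. We put
\[
u(t):=e^{tL}\bullet .
\]
This is a real symmetric unit vector, and $u(-t)=(-1)^Nu(t)$. The same norm bound and Gronwall's lemma, applied to $\min(S,K)$ with $K\to\infty$, show that $\log\langle u(t),Su(t)\rangle$ is finite and Lipschitz continuous in $t$.

The recursive definition of trees gives $\ell^2(\T)=\mathbb C\bullet\oplus\,\ell^2(\T)^{\otimes d}$. On the second summand $L$ acts as the sum of $d$ copies of itself, apart from a rank two term that couples $\bullet$ to $\bullet^{\otimes d}$. With $G(t):=\langle\bullet,u(t)\rangle$, Duhamel's formula yields
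\begin{equation}\label{eq:rec}
u(t)=G(t)\bullet\ \oplus\int_0^tG(t-s)\,u(s)^{\otimes d}\dd s .
\end{equation}
Since $G'(t)=-\langle\bullet^{\otimes d},u(t)\rangle$, this function $G$ solves \eqref{eq:SD}. It is even and positive definite, with $|G|\le1$ and $|G'|\le1$, and $\langle u(t),u(t')\rangle=G(t-t')=:G_0(t,t')$. Moreover, \eqref{eq:rec} shows that $\langle u(t),Su(t')\rangle$ solves \eqref{eq:ladder}. Therefore
\[
m(t)=\langle u(t),Su(t)\rangle,\qquad\text{and $\log m$ is Lipschitz continuous.}
\]

For kernels $K$ on $[0,\infty)^2$ we use the notation
\[
\cG K(t,t'):=\int_0^t\!\!\int_0^{t'}G(t-s)G(t'-s')K(s,s')\dd s'\dd s,\qquad\cK K:=d\,\cG[G_0^{d-1}K].
\]
Products of kernels are pointwise. Both maps preserve positive semidefinite kernels. We have $M=\sum_{k\ge0}M_k$ with $M_k:=\cK^k(G\otimes G)$. By \eqref{eq:rec}, $M_k(t,t)$ is the mean number, in the state $u(t)$, of leaves with exactly $k$ vertices above them. It satisfies
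\begin{equation}\label{eq:Mk}
M_k(t,t)\le d^kt^{2k}/(k!)^2 .
\end{equation}
For a positive semidefinite kernel $K$ and $\gamma>0$ we put
\[
\|K\|_\gamma:=\int_0^\infty e^{-\gamma t}K(t,t)\dd t,\qquad
\widehat K(\omega):=\int_0^\infty\!\!\int_0^\infty e^{-(\gamma/2+i\omega)t-(\gamma/2-i\omega)t'}K(t,t')\dd t'\dd t\ \ge0 .
\]
Writing $K$ as a Gram kernel and using Plancherel's theorem, we find
\begin{equation}\label{eq:transform}
\|K\|_\gamma=\frac1{2\pi}\int\widehat K,\qquad\widehat{\cG K}=f_\gamma^2\,\widehat K,\qquad\widehat{\cK K}=d\,f_\gamma^2\,(\nu*\widehat K).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:lambda}]
We first show that $G$ decays. Let $\widehat\Sigma$ be the Laplace transform of $G^d$. By \eqref{eq:SD} we have $\widehat G(z)=1/(z+\widehat\Sigma(z))$ for $\re z>0$. Both $G$ and $G^d$ are Fourier transforms of probability measures. So $\re\widehat G$ and $\re\widehat\Sigma$ are positive and have integral $\pi$ along every vertical line. Also $\re\widehat G\le|\widehat G|\le1/\re\widehat\Sigma$. Integrating along $\re z=\eta$ gives
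\[
\int_\R e^{-2\eta|t|}G(t)^p\dd t=\frac2\pi\int\re\widehat G\,\re\widehat\Sigma\le\frac2\pi\int\bigl(\re\widehat G\,\re\widehat\Sigma\bigr)^{1/2}\le2 .
\]
Thus $G\in L^p(\R)$, and $G(t)\to0$ as $t\to\infty$ because $G$ is Lipschitz. Since $2(d-1)\ge p$, the measure $\nu$ has an even density in $L^2$.

The function $f_\gamma$ is continuous, strictly positive, square integrable and bounded by $2/\gamma$. Hence $B_\gamma$ is a Hilbert--Schmidt operator with a nonnegative kernel. It is positive semidefinite because $G^{d-1}\ge0$. The kernel of $B_\gamma^2$ is positive near the diagonal, since $\nu*\nu$ is continuous and positive at zero, so $B_\gamma$ is irreducible. By the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS}, $\rho(\gamma):=\|B_\gamma\|$ is a simple eigenvalue with a strictly positive eigenfunction. From \eqref{eq:transform} we get
\[
I_k(\gamma):=\|M_k\|_\gamma=\frac1{2\pi}\langle f_\gamma,B_\gamma^kf_\gamma\rangle .
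\]
Therefore $I_k\le I_0\rho^k$ and $I_k^{1/k}\to\rho$. Each $I_k$ is log-convex in $\gamma$, so $\log\rho$ is convex. It tends to $-\infty$ because $\rho(\gamma)\le4d/\gamma^2$. Hence its one-sided derivatives are strictly negative.

Next, \eqref{eq:rec} gives $G_0=G\otimes G+d^{-1}\cK G_0$, and so $G_0=\sum_kd^{-k}M_k$. If $\rho(\gamma)\le1$, this implies
\[
\frac1\gamma=\sum_kd^{-k}I_k(\gamma)\le\frac d{d-1}\int_0^\infty e^{-\gamma t}G(t)^2\dd t ,
\]
which is false for small $\gamma$ since $G(t)\to0$. This proves that $\rho(\lambda)=1$ for exactly one $\lambda>0$.

For $\gamma>\lambda$ we now have
\begin{equation}\label{eq:laplace}
\int_0^\infty e^{-\gamma t}m(t)\dd t=\frac1{2\pi}\int f_\gamma\,(1-B_\gamma)^{-1}f_\gamma .
\end{equation}
The formula $f_\gamma(\omega)=\widehat G(\gamma/2+i\omega)^{1/2}\widehat G(\gamma/2-i\omega)^{1/2}$ continues $f_\gamma$ analytically to $\re\gamma>0$, with values in $L^2\cap L^\infty$. Here we used $\re\widehat G>0$ and $|z\widehat G(z)|\le1+1/\re z$. By analytic perturbation theory for a simple isolated eigenvalue \cite[Theorem XII.8]{RS}, the right hand side of \eqref{eq:laplace} is meromorphic near $\gamma=\lambda$. It has a simple pole there, with a residue $r_0>0$.

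We conclude by a Tauberian argument. Let $F(t):=e^{-\lambda t}m(t)$. The Laplace transform of $F-r_0$ is analytic near the origin. Choose an even Schwartz function $\varphi\ge0$ with $\varphi(0)>0$ and $\int\varphi=1$ whose Fourier transform is supported close enough to the origin. We express $\int_0^\infty\varphi(t-s)(F(s)-r_0)e^{-\varepsilon s}\dd s$ by Parseval's formula and let $\varepsilon\downarrow0$. The Riemann--Lebesgue lemma then gives
\[
\lim_{t\to\infty}\int_0^\infty\varphi(t-s)F(s)\dd s=r_0 .
\]
As $\log F$ is Lipschitz, it follows first that $F$ is bounded. Consequently, for a large fixed $K$, the region $|t-s|>K$ contributes at most $r_0/2$ to the integral. Using the Lipschitz property once more, we see that $F$ is bounded away from zero.
\end{proof}

We shall also need to know that trees much larger than the average are very unlikely. The proof is given in the Appendix.

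\begin{lemma}[Tails of size and height]\label{lem:tails}
Let $|t|\le t_0$. Then
\[
\langle u(t),e^{\theta N}u(t)\rangle\le2\qquad\text{for }\ \theta=c\,(1+t_0)^{-4}e^{-\lambda t_0}.
\]
If $h\ge C(1+t_0)$, then the sum of $u(t)(T)^2$ over all trees of height larger than $h$ is at most $e^{-h}$.
\end{lemma}

\section{Moment method}\label{sec:moments}

We return to finite $n$. For matrices $Z$ depending on the couplings we use the norms $\|Z\|_k:=(\E\tr|Z|^k)^{1/k}$, which obey H\"older's inequality. For a multi-index $\bn=(n_a)$ let $\wick{g^\bn}$ be the Wick product, that is, the product of the monic Hermite polynomials of degree $n_a$ in $g_a$. The elements $\wick{g^\bn}\,\psi_Q$ form an orthogonal basis, with squared norms $\prod_an_a!$. On their span we define the associative \emph{normal product}
\[
\bigl(\wick{g^\bn}\,\psi_Q\bigr)\diamond\bigl(\wick{g^{\bn'}}\,\psi_{Q'}\bigr):=
\begin{cases}\wick{g^{\bn+\bn'}}\,\psi_Q\psi_{Q'}&\text{if }Q\cap Q'=\emptyset,\\0&\text{otherwise.}\end{cases}
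\]
In this product the couplings commute and the fermions anticommute. With $\kappa:=-i^{p/2+1}J/d!$ we attach an operator to every tree by $\Psi_x(\bullet):=\psi_x$ and
\begin{equation}\label{eq:Psi}
\Psi_x\bigl((T_1,\dots,T_d)\bigr):=\kappa\sum_{j_1,\dots,j_d=1}^ng_{xj_1\dots j_d}\diamond\Psi_{j_1}(T_1)\diamond\dots\diamond\Psi_{j_d}(T_d).
\end{equation}
We extend $\Psi_x$ linearly. Thus $\Psi_x(T)$ is a sum over all \emph{labellings} of the edges of $T$ by $\{1,\dots,n\}$ that give the root edge the label $x$. Each vertex contributes a coupling and each leaf a fermion. A term is nonzero exactly when the labels at each vertex are distinct and the labels of the leaves are distinct. All other coincidences of labels are allowed, and this will be important. Each term is Hermitian, since $\bar\kappa=(-1)^{d(d-1)/2}\kappa$. It does not change when subtrees are reordered, since $g$ is antisymmetric and each subtree has an odd number of leaves.

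The moments of these operators are sums over the following objects. Let $k$ be even. A \emph{pattern} $\pi$ on the trees $T_1,\dots,T_k$ consists of
\begin{enumerate}[(i)]
\item a pairing of all vertices, together with a bijection between the $p$ edge ends at the two vertices of each pair, and
\item a pairing of all tips,
\end{enumerate}
such that no pair lies within a single tree. A pattern glues each end of an edge to an end of an edge in another tree. The only exceptions are the upper ends of the root edges. In this way the edges line up into \emph{strands}. There are $k/2$ open strands, each joining two roots, and the remaining strands are \emph{loops}. Every strand has a length $\ell\ge2$, counted in edges, and we define
\[
\ord\pi:=\sum_{\text{strands}}\frac{\ell-2}2 .
\]

We apply Wick's theorem to the Gaussians, using $\E g_{i_1\dots i_p}g_{j_1\dots j_p}=\det(\delta_{i_rj_s})$, and to the trace of the fermions. Normal ordering excludes contractions within one tree. Labels must be constant along strands, so every loop gives a factor $n$. Since $|\kappa|=(d!\,n^d)^{-1/2}$, every non-root edge gives a factor $n^{-1/2}$. With $N:=\sum_jN(T_j)$ we obtain the exact formula
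\begin{equation}\label{eq:wick}
\E\tr\Psi_{x_1}(T_1)\cdots\Psi_{x_k}(T_k)=(d!)^{-N/2}\sum_\pi\epsilon(\pi)\,n^{-\ord\pi}.
\end{equation}
The sum runs over the patterns whose open strands join roots with equal labels. The phases $\epsilon(\pi)$ do not depend on $n$. The order is an integer, because it equals $dN/2$ minus the number of loops and $N$ is even.

For $R,h\ge1$ let $\cV(R,h)$ be the space of real symmetric functions supported on trees with at most $R$ edges and height at most $h$. We write $\|w\|$ for the $\ell^2$ norm. The next lemma is the main combinatorial estimate.

\begin{lemma}[Absolute convergence of the Wick expansion]\label{lem:patterns}
For every even $k$ there are constants $c_k,C_k>0$ such that, for $w_1,\dots,w_k\in\cV(R,h)$ and $z=c_k/(R^2h)$,
\[
\sum_{T_1,\dots,T_k}\ \prod_{j=1}^k|w_j(T_j)|\ (d!)^{-N/2}\sum_\pi z^{\ord\pi}\le C_k\prod_{j=1}^k\|w_j\| .
\]
\end{lemma}

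\begin{proof}
The ends at a vertex carry a cyclic order: first the edge above it, then the $d$ edges below it. Call a pattern \emph{orderly} if all its bijections preserve these cyclic orders. For each pair of vertices, exactly one reordering of the subtrees at the vertex in the later tree makes the bijection order preserving. This defines a $(d!)^{N/2}$-to-one map from trees with a pattern to trees with an orderly pattern. The map changes neither $\ord\pi$ nor the values $w_j(T_j)$. We may therefore drop the factor $(d!)^{-N/2}$ and sum over orderly patterns only.

Call an edge \emph{ordinary} if it lies on a loop of length two, and \emph{special} otherwise. In particular, root edges are special. Removing the special edges cuts each tree into \emph{pieces}, and a piece may consist of a single tip. The ends of the special edges stay attached to the pieces as \emph{stubs}. Each piece has exactly one stub that is a lower end, namely that of the special edge above it. Its other stubs are upper ends. Both ends of an ordinary edge are glued to the same edge. Hence the pattern maps each piece isomorphically onto a piece of one other tree, preserving stubs and cyclic orders. We call a glued pair of stubs a \emph{junction}.

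We claim that every loop of length three contains an edge with another special edge below it in its own tree. Suppose that a special edge has no special edge below it. Then the piece below it has only one stub. The same is true of the matching piece, so the stub of the matching piece is also a lower end. If this happened for all three edges of the loop, its three lower ends would be paired among themselves, which is impossible. In every loop of length three we fix one edge as in the claim and call it \emph{designated}.

Suppose that there are $r$ loops of length three and $r'$ longer loops. We enumerate both families, which can be done in $r!\,r'!$ ways, and choose a starting edge and a direction on each loop. Now every special edge and every junction has a name. The \emph{skeleton} records the lengths of the strands other than the ordinary loops, the tree to which each named edge belongs, and the designated edges. Let $\Lambda$ be the number of special edges that are not root edges.

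Fix a skeleton. For $j\ne l$ let $F_{jl}=F_{lj}$ be the collection of pieces shared by $T_j$ and $T_l$. We regard them as abstract trees with cyclic orders, whose stubs are named by junctions. The collections $(F_{jl})_{l\ne j}$ determine $T_j$ with its named special edges. All the $F_{jl}$ together determine the trees and the named pattern. Define a function $\phi_j$ of $(F_{jl})_{l\ne j}$ as follows. It equals $|w_j(T_j)|$ if the pieces assemble to a tree $T_j$ in which every designated edge has a special edge below it, and it is zero otherwise.

Each variable $F_{jl}$ occurs in exactly two of the functions $\phi_j$. In this situation the generalised Cauchy--Schwarz inequality \cite{Finner} states that
\[
\sum_{(F_{jl})}\prod_j\phi_j\le\prod_j\|\phi_j\|_{\ell^2}.
\]
The argument of $\phi_j$ is recovered from $T_j$ and from the positions and directions of its named edges. The root edge is fixed. Any other edge that is not designated has at most $2R$ choices, and we place these edges first. A designated edge lies above a lowest special edge, which is not designated and has thus already been placed. So it has at most $2\Lambda h$ choices. Using $\Lambda^r\le r!\,e^\Lambda$ we find
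\[
\prod_j\|\phi_j\|_{\ell^2}\le(2R)^{(\Lambda-r)/2}(2\Lambda h)^{r/2}\prod_j\|w_j\|
\le\sqrt{r!}\,(2eR)^{\Lambda/2}(h/R)^{r/2}\prod_j\|w_j\| .
\]

It remains to multiply by $z^{\ord\pi}/(r!\,r'!)$ and to sum over the skeletons. Put $A:=k\sqrt{2e}$. Since each named edge belongs to one of $k$ trees, the sum in the lemma is at most $\prod_j\|w_j\|$ times
\[
k!\,\Bigl(\sum_{\ell\ge2}\bigl(A\sqrt{Rz}\bigr)^{\ell-2}\Bigr)^{k/2}\cdot
\sum_{r\ge0}\frac{\bigl(3A^3R\sqrt{hz}\bigr)^r}{\sqrt{r!}}\cdot
\exp\Bigl(\sum_{\ell\ge4}A^\ell R^2z\,(Rz)^{(\ell-4)/2}\Bigr).
\]
The three factors account for the open strands, the loops of length three and the longer loops. They are bounded for $z=c_k/(R^2h)$ if $c_k$ is small.
\end{proof}

From now on we write
\[
\delta^2:=R^2h/n
\]
and assume that $\delta$ is smaller than a suitable constant. We only use $k\le8$. By Lemma \ref{lem:patterns}, the patterns of order $j$ contribute at most $C(C\delta^2)^j\prod_l\|w_l\|$, in absolute value, to the expectation of a product of operators $\Psi_{x_l}(w_l)$. In particular,
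\begin{equation}\label{eq:norms}
\|\Psi_x(w)\|_8\le C\|w\|,\qquad\|\Psi_x(w)\|_2^2=(1+O(\delta^2))\|w\|^2\qquad\text{for }w\in\cV(R,h).
\end{equation}
For the second relation, note that the patterns of order zero on two trees $T,T'$ are the isomorphisms from $T$ to $T'$ that are allowed to reorder subtrees. For given $T$ there are $(d!)^{N(T)}$ choices of $T'$ together with an isomorphism. Each has phase one, since it contracts a Hermitian term of \eqref{eq:Psi} with itself.

\section{Finite systems}\label{sec:finite}

We now compare the Heisenberg evolution with the growth of trees. The anticommutator that we want to compute will have norm about $\delta$. It is therefore essential that the error in the following lemma is $\delta^2$ and not $\delta$.

\begin{lemma}\label{lem:intertwine}
For $w\in\cV(R,h)$ we have
\[
\bigl\|\,i[H,\Psi_x(w)]-\Psi_x(Lw)\bigr\|_2\le C\delta^2\|w\| .
\]
\end{lemma}

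\begin{proof}
Multiplication by $g_a$ equals $b_a^*+b_a$, where $b_a^*Z=g_a\diamond Z$ and $b_a=\partial/\partial g_a$. Let $A_a^{(r)}$ map $\psi_Q$ to $i^{p/2+1}J\psi_a\psi_Q$ if $|a\cap Q|=r$, and to zero otherwise. Its adjoint is $-A_a^{(p-r)}$. Since $\psi_a$ and $\psi_Q$ commute unless $|a\cap Q|$ is odd, we have $i[H,\cdot\,]=D_++D_-+D'$ with
\[
D_+:=\sum_ab_a^*A_a^{(1)},\qquad D_-:=\sum_ab_aA_a^{(d)},\qquad
D':=\sum_{r\ge3\text{ odd}}\ \sum_a\bigl(b_a^*A_a^{(r)}+b_aA_a^{(p-r)}\bigr).
\]
We treat the three terms separately.

Suppose that $Z$ has degree at most $R$ in the couplings and involves only sets with $|Q|\le R+p$. There are at most $CR^rn^{p-r}$ sets $a$ with $|a\cap Q|=r$. Hence, for $r\ge3$,
\[
\Bigl\|\sum_ab_a^*A_a^{(r)}Z\Bigr\|_2^2\le(R+1)\sum_a\|A_a^{(r)}Z\|_2^2\le CR^{r+1}n^{1-r}\|Z\|_2^2\le C\frac{R^4}{n^2}\|Z\|_2^2 .
\]
The other terms of $D'$ are adjoints of these, up to a sign. With \eqref{eq:norms} we get $\|D'\Psi_x(w)\|_2\le C\delta^2\|w\|$.

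The operator $D_+$ is a derivation for the normal product. It annihilates the couplings and maps $\psi_j$ to $\kappa\sum g_{jj_1\dots j_d}\diamond\psi_{j_1}\diamond\dots\diamond\psi_{j_d}$. Therefore $D_+\Psi_x(w)=\Psi_x(L_+w)$ holds exactly.

The operator $D_-$ acts on a labelled tree by deleting one vertex $v$. It requires that exactly $d$ of the $p$ labels at $v$ are labels of leaves. First let $v$ be \emph{terminal}, meaning that all edges below it are leaves. Let $T'\to T$ be the tree in which $v$ and these leaves are removed. The requirement says that the leaves of $T'$ have distinct labels. The removed leaves can then be labelled in $(n-S')(n-S'-1)\cdots(n-S'-d+1)$ ways, where $S'=S(T')$. Each way reproduces the corresponding term of $\Psi_x(T')$ with the factor
\[
\kappa\,i^{p/2+1}J\,(-1)^{d(d-1)/2}=-n^{-d}.
\]
The terminal vertices thus contribute $-\Psi_x\bigl((1-\vartheta)L_-w\bigr)$, where $\vartheta$ is a function of $S$ with $|\vartheta|\le CR/n$. As $\|L_-w\|\le CR\|w\|$, this differs from $-\Psi_x(L_-w)$ by at most $C\delta^2\|w\|$.

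It remains to bound the contribution $\cR$ of the non-terminal vertices. Given $\bn$, define the degree of a site $j$ by $\deg j:=\delta_{jx}+\sum_{a\ni j}n_a$. In a labelled tree with at least one vertex, a leaf contributes one to the degree of its label, and any other edge contributes two. In particular the set $Q$ consists of the sites of odd degree, so it is determined by $\bn$. Let $\Phi$ be the scalar polynomial obtained from $\Psi_x(w)$ by dropping the fermions and replacing the coefficient of every labelled tree by its modulus.

At a non-terminal vertex $v$ at least two edges are not leaves. Let $a$ be the set of labels at $v$. If $v$ contributes to $\cR$, then one of these edges shares its label with a leaf. Hence
\begin{enumerate}[(a)]
\item $a$ contains a site of degree at least three, and
\item after the deletion of $v$, at least two sites of $a$ still have positive degree.
\end{enumerate}
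Let $P_a$ be the projection onto those $\wick{g^\bn}$ with $n_a\ge1$ that satisfy (a) and (b). The coefficients of $\cR$ are bounded in modulus by those of $J\sum_ab_aP_a\Phi$. By (b), at most $CR^2n^{p-2}$ sets $a$ contribute to any given coefficient. The Cauchy--Schwarz inequality and (a) give
\[
\|\cR\|_2^2\le C\frac{R^2}n\sum_a\|b_aP_a\Phi\|_2^2\le C\frac{R^2}n\,\langle\Phi,\Xi\,\Phi\rangle,\qquad
\Xi:=\sum_{j:\ \deg j\ge3}\deg j .
\]

For a labelled tree, $\Xi$ is at most twice the number of edges that share their label with another edge. We expand $\langle\Phi,\Xi\,\Phi\rangle$ as in \eqref{eq:wick}. A matching of the equal couplings of two labelled trees determines a pattern $\pi$ along whose strands the labels are constant. An edge can share its label for two reasons. It may lie on a strand of length at least three, which applies to at most $6\ord\pi$ edges. Or its strand may have the same label as another strand. On average over the labels of the loops, this applies to at most $R^2/n$ edges of the first tree. Lemma \ref{lem:patterns} now yields
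\[
\langle\Phi,\Xi\,\Phi\rangle\le C\sum_{j\ge0}\Bigl(j+\frac{R^2}n\Bigr)(C\delta^2)^j\|w\|^2\le C\delta^2\|w\|^2 .
\]
Hence $\|\cR\|_2\le C\delta^2\|w\|$, which completes the proof.
\end{proof}

For a time $0\le t_0\le\lambda^{-1}\log n$ we choose
\begin{equation}\label{eq:param}
R:=e^{\lambda t_0}(\log n)^6,\qquad h:=(\log n)^2,\qquad\text{so that}\qquad\delta^2=\frac{e^{2\lambda t_0}}n(\log n)^{14}.
\end{equation}
Let $\Pi$ be the restriction to trees with at most $R$ edges and height at most $h$, and let $v(s):=\Pi u(s)\in\cV(R,h)$. By Lemma \ref{lem:tails}, for $|s|\le t_0$ the part of $u(s)$ on trees with more than $R-d$ edges or height more than $h-1$ has norm at most $Ce^{-c(\log n)^2}$.

\begin{prop}\label{prop:approx}
If $\delta$ in \eqref{eq:param} is smaller than a suitable constant, then
\[
\bigl\|\psi_x(\pm t_0)-\Psi_x(v(\pm t_0))\bigr\|_2\le C\delta^2\log n .
\]
\end{prop}

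\begin{proof}
The vector $Lv-v'=(1-\Pi)L\Pi u-\Pi L(1-\Pi)u$ lies in $\cV(R+d,h+1)$. It involves only the part of $u$ just mentioned, so its norm is at most $CRe^{-c(\log n)^2}$. Together with \eqref{eq:norms} and Lemma \ref{lem:intertwine}, this gives
\[
\Bigl\|\,i[H,\Psi_x(v(s))]-\frac{\mathrm d}{\mathrm ds}\Psi_x(v(s))\Bigr\|_2\le C\delta^2\qquad\text{for }|s|\le t_0 .
\]
We have $\Psi_x(v(0))=\psi_x$, and conjugation by $e^{isH}$ preserves $\|\cdot\|_2$. The claim follows from Duhamel's formula.
\end{proof}

Proposition \ref{prop:approx} reaches only half of the scrambling time, but this is enough for the main result.

\begin{detailed}[Detailed version]
Let $n$ be large. With probability at least $1-e^{-n^{1/3}}$, the bounds
\[
\Bigl|\frac{s_x(t)}{m(t)}-1\Bigr|\le C\Bigl(\frac{e^{\lambda t}}n\Bigr)^{1/6}(\log n)^{19},\qquad
\bigl|nC_{xy}(t)-s_x(t)\bigr|\le2
\]
hold for all $x\ne y$ and all $0\le t\le t_n$. The first error is at most $C/\log n$.
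\end{detailed}

\begin{proof}
The main part of the proof is the estimate of the expectation,
\begin{equation}\label{eq:mean}
\Bigl|\frac{\E s_x(t)}{m(t)}-1\Bigr|\le C\Bigl(\frac{e^{\lambda t}}n\Bigr)^{1/6}(\log n)^{19}\qquad\text{for }0\le t\le t_n .
\end{equation}
The law of $H$ is invariant under permutations of the fermions. So $\E s_x=(n-1)\E C_{12}+\E C_{11}$, and
\begin{equation}\label{eq:sC}
|\E s_x(t)-n\E C_{12}(t)|\le1 .
\end{equation}

We begin with the short times $e^{\lambda t}\le n^{1/7}$, for which we take $t_0=t$. Let $\mathsf S$ be the map $\psi_Q\mapsto|Q|\psi_Q$. Then $\E s_x(t)=\|\mathsf S^{1/2}\psi_x(t)\|_2^2$ and $\mathsf S^{1/2}\Psi_x(v)=\Psi_x(S^{1/2}v)$. Since $\mathsf S\le n$, Proposition \ref{prop:approx} gives
\[
\Bigl|\sqrt{\E s_x(t)}-\|\Psi_x(S^{1/2}v(t))\|_2\Bigr|\le C\sqrt n\,\delta^2\log n\le Cn^{-1/5}.
\]
By \eqref{eq:norms} and Lemma \ref{lem:tails}, the squared norm on the left is $(1+O(\delta^2))m(t)$. Thus
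\begin{equation}\label{eq:short}
\E s_x(t)=\bigl(1+O(n^{-1/5})\bigr)m(t)\qquad\text{if }e^{\lambda t}\le n^{1/7},
\end{equation}
which proves \eqref{eq:mean} for these times.

For general $t\le t_n$ we take $t_0=t/2$. Then $\delta^2=e^{\lambda t}(\log n)^{14}/n$ is small, and
\[
\E C_{12}(t)=\tfrac14\bigl\|\{\psi_1(t_0),\psi_2(-t_0)\}\bigr\|_2^2 .
\]
Put $X:=\Psi_1(v(t_0))$ and $Y:=\Psi_2(v(-t_0))$. Let $E_1:=\psi_1(t_0)-X$ and $E_2:=\psi_2(-t_0)-Y$. We have
\[
\{\psi_1(t_0),\psi_2(-t_0)\}-\{X,Y\}=\{E_1,\psi_2(-t_0)\}+\{X,E_2\}.
\]
The first term on the right has norm at most $2\|E_1\|_2$, because $\psi_2(-t_0)$ is unitary. For the second term, H\"older's inequality gives
\[
\|\{X,E_2\}\|_2\le2\|X\|_8\|E_2\|_{8/3}\le2\|X\|_8\|E_2\|_2^{2/3}\|E_2\|_8^{1/3}.
\]
The norms $\|X\|_8$ and $\|E_2\|_8$ are bounded by \eqref{eq:norms}. With Proposition \ref{prop:approx} we conclude that
\begin{equation}\label{eq:replace}
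\bigl\|\{\psi_1(t_0),\psi_2(-t_0)\}-\{X,Y\}\bigr\|_2\le C\delta^{4/3}\log n .
\end{equation}

Next we expand $\frac14\|\{X,Y\}\|_2^2=\frac12\E\tr XYXY+\frac12\E\tr XYYX$ by \eqref{eq:wick}. A pattern of order zero matches the two trees with root label $1$ to each other, and likewise the two trees with root label $2$. Every tree has an odd number of leaves. So such a pattern has opposite signs in the two traces, and the order zero cancels. By Lemma \ref{lem:patterns},
\[
\tfrac14\|\{X,Y\}\|_2^2=\frac{\alpha_n}n+O(\delta^4),\qquad|\alpha_n|\le CR^2h ,
\]
where $\alpha_n$ is the sum over the patterns of order one. In particular $\|\{X,Y\}\|_2\le C\delta$. Combining this with \eqref{eq:replace}, we obtain
\begin{equation}\label{eq:alpha}
\bigl|n\E C_{12}(t)-\alpha_n\bigr|\le Cn\delta^{7/3}(\log n)^2\le Ce^{\lambda t}\Bigl(\frac{e^{\lambda t}}n\Bigr)^{1/6}(\log n)^{19}.
\end{equation}

We identify $\alpha_n$ without evaluating any pattern. It is the value at the vectors $\Pi u(\pm t_0)$ of a quadrilinear form that does not depend on $n$. By Lemma \ref{lem:patterns}, this form has norm at most $CR^2h$ on $\cV(R,h)$. Thus $\alpha_n$ depends on $n$ only through the cutoff $\Pi$. Keep $t$ fixed and consider the system sizes $n_k:=n^{2^k}$, $k\ge0$. Lemma \ref{lem:tails} gives
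\[
|\alpha_{n_{k+1}}-\alpha_{n_k}|\le Ce^{\lambda t}(\log n_k)^{14}e^{-c(\log n_k)^2}.
\]
Since $e^{\lambda t}\le n$, the sequence $\alpha_{n_k}$ converges to a limit $\alpha$ with $|\alpha_n-\alpha|\le1$ for large $n$. Now apply \eqref{eq:sC}, \eqref{eq:short} and \eqref{eq:alpha} to the system of size $n_k$ and let $k\to\infty$. This shows that $|\alpha-m(t)|\le1$. Returning to the original $n$, we have proved
\[
|\E s_x(t)-m(t)|\le3+Ce^{\lambda t}\Bigl(\frac{e^{\lambda t}}n\Bigr)^{1/6}(\log n)^{19}.
\]
If $e^{\lambda t}\ge n^{1/7}$, then the constant $3$ can be absorbed in the second term. Since $m(t)\ge ce^{\lambda t}$, this completes the proof of \eqref{eq:mean}.

It remains to remove the expectation. A change of the couplings in the direction of a unit vector changes $H$ at a rate $V$ with $\tr V^2=J^2/4$. It changes $\psi_x(t)$ at the rate $i\int_0^t[e^{isH}Ve^{-isH},\psi_x(t)]\dd s$. Hence $C_{xy}(t)$ is a Lipschitz function of the couplings, with constant $2tJ\le Ctn^{-3/2}$. Gaussian concentration gives
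\[
\mathbf P\bigl(|C_{xy}(t)-\E C_{xy}(t)|>n^{-5/4}\bigr)\le2\exp\bigl(-cn^{1/2}/(\log n)^2\bigr)\qquad\text{for }t\le t_n .
\]
Moreover $|\partial_tC_{xy}|\le4(\tr H^2)^{1/2}$. Here $\E\tr H^2\le Cn$, and $\tr H^2\le Cn$ outside an event of probability $e^{-cn}$. We take a union bound over all $x,y$ and over a grid of times with spacing $n^{-2}$. With the required probability, $|C_{xy}(t)-\E C_{xy}(t)|\le2n^{-5/4}$ then holds for all $x,y$ and all $t\le t_n$. In particular $|s_x(t)-\E s_x(t)|\le2n^{-1/4}$. Both claims now follow from \eqref{eq:mean} and \eqref{eq:sC}.
\end{proof}

\section*{Appendix: Proof of the tail estimate}

\begin{proof}[Proof of Lemma \ref{lem:tails}]
We may assume that $t\ge0$. A tree of height larger than $h$ has a leaf with at least $\lfloor h\rfloor$ vertices above it. The second claim therefore follows by summing \eqref{eq:Mk} over $k\ge\lfloor h\rfloor$.

For the first claim we put $\gamma:=\lambda+(1+t_0)^{-1}$. Let $K$ be a bounded positive semidefinite kernel supported in $[0,t_0]^2$. By \eqref{eq:transform} and the symmetry of $B_\gamma$,
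\begin{equation}\label{eq:resolvent}
\sum_{k\ge0}\|\cK^k\cG K\|_\gamma=\frac1{2\pi}\sum_{k\ge0}\langle B_\gamma^kf_\gamma,f_\gamma\widehat K\rangle
=\frac1{2\pi}\int\widehat M\,\widehat K\le\Gamma\,\|K\|_\gamma,\qquad\Gamma:=C(1+t_0)^2 .
\end{equation}
In the last step we used $\widehat M(\omega)\le\bigl(\int_0^\infty e^{-\gamma t/2}\sqrt{m(t)}\dd t\bigr)^2$ and Proposition \ref{prop:lambda}. Also, $|G|\le1$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:sup}
\cG K(t,t)\le\Bigl(\int_0^t\sqrt{K(s,s)}\dd s\Bigr)^2\le Ce^{\lambda t_0}\|K\|_\gamma\qquad\text{for }t\le t_0 .
\end{equation}
The values of $\cG K$ on $[0,t_0]^2$ depend only on the values of $K$ there. From now on we restrict all kernels to this square.

Let $N_j$ be the number of vertices that have fewer than $j$ vertices above them. This is a bounded function on $\T$. For $0\le\theta\le1$ define
\[
\Delta_j(t,t'):=\langle u(t),(e^{\theta N_j}-1)u(t')\rangle .
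\]
In the sense of positive semidefinite kernels we have $0=\Delta_0\le\Delta_1\le\dots$. The recursion \eqref{eq:rec} gives
\[
\Delta_{j+1}=\cG\bigl[e^\theta(G_0+\Delta_j)^d-G_0^d\bigr]=\cK\Delta_j+\cG K_j,\qquad
K_j:=(e^\theta-1)(G_0+\Delta_j)^d+\sum_{l=2}^d\binom dlG_0^{d-l}\Delta_j^l .
\]
By the Schur product theorem, $K_j$ is positive semidefinite. Hence $\Delta_{j+1}\le\cK\Delta_{j+1}+\cG K_j$, and by iteration $\Delta_{j+1}\le\sum_k\cK^k\cG K_j$.

We show by induction on $j$ that
\begin{equation}\label{eq:induction}
\|\Delta_j\|_\gamma\le2C_1\Gamma\theta,\qquad\sup_{t\le t_0}\Delta_j(t,t)\le\eta:=(2C_1\Gamma)^{-1},
\end{equation}
where $C_1$ is a large constant, so that $\eta\le1$. This is trivial for $j=0$. If it holds for $j$, then
\[
\|K_j\|_\gamma\le C_1\theta+C_1\eta\|\Delta_j\|_\gamma\le2C_1\theta .
\]
Now \eqref{eq:resolvent} gives the first bound for $j+1$. From \eqref{eq:sup} we get
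\[
\Delta_{j+1}(t,t)\le Ce^{\lambda t_0}\bigl(d\|\Delta_j\|_\gamma+\|K_j\|_\gamma\bigr)\le Ce^{\lambda t_0}\Gamma\theta .
\]
This is at most $\eta$ if $\theta=c(1+t_0)^{-4}e^{-\lambda t_0}$ with a small $c$, which proves \eqref{eq:induction}. Letting $j\to\infty$, we obtain $\langle u(t),e^{\theta N}u(t)\rangle\le1+\eta\le2$ by monotone convergence.
\end{proof}

\end{document}
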